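# The Calderón problem on Riemann surfaces: one boundary arc and the sharp integrability threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that Cauchy data on an arbitrary nonempty open part of the boundary determine a compact Riemann surface together with a complex potential on it. The potential may be any function in $L\log L$, in particular in $L^p$ with $p>1$, or any measure whose total variation is infinitesimally form bounded. It is enough that the data agree up to a finite-dimensional defect. Uniqueness fails in every Orlicz class not contained in $L\log L$, in particular in $L^1$.

## 1. Introduction

### 1.1. Known results

The Calderón problem asks whether the boundary Cauchy data of $-\Delta_g+V$ determine $V$. In two dimensions the first result for general potentials is due to Bukhgeim [Bu]. To our knowledge, the strongest results are the following.

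- **Planar domains, full data.** Blåsten, Tzou and Wang [BTW] treated $V\in L^p$, $p>4/3$. In September 2026, Cârstea and Wang [CW] and Feizmohammadi [Fe] independently reached every $p>1$.
- **A known Riemann surface, full data.** Ma [Ma] treated $p>4/3$ and asked about $1<p\le 4/3$.
- **Data on part of the boundary.** The results here require derivatives of $V$. Following Imanuvilov, Uhlmann and Yamamoto [IUY1], uniqueness is known for $W^{1,p}$ potentials, $p>2$, in the plane [IY], and for $C^{1,\alpha}$ potentials on a known surface [GT1]. Smooth unknown metrics on planar domains are treated in [IUY2].
- **An unknown surface.** Lassas and Uhlmann [LU] treated $V=0$. Cârstea, Liimatainen and Tzou [CLT] treated smooth metrics and potentials with full data.

### 1.2. Results

A *surface* is a compact connected orientable smooth two-manifold $M$ with nonempty boundary and a Riemannian metric $g$. The metric need only be measurable and uniformly comparable to a smooth one. By the measurable Riemann mapping theorem [AIM], $g$ and an orientation define a complex structure on the interior. *Conformal* means holomorphic or antiholomorphic.

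A finite complex Borel measure $V$ on $M$ with $|V|(\partial M)=0$ is *admissible* if for every $\varepsilon>0$ there is $C_\varepsilon$ such that

$$
\int |u|^2\,d|V|\le \varepsilon\|du\|_{L^2}^2+C_\varepsilon\|u\|_{L^2}^2,\qquad u\in C^\infty(M). \tag{1}
$$

By the lemmas of Rellich and Ehrling, (1) holds exactly when restriction extends to a compact operator $H^1(M)\to L^2(|V|)$. We use this operator to integrate $H^1$ functions against $V$. It commutes with multiplication by smooth functions and is ordinary restriction on $C\cap H^1$. Since points have zero capacity, $V$ has no atoms. A function $q$ is identified with the measure $q\,dv_g$.

Define the bilinear form

$$
\mathcal E_V(u,v)=\int du\wedge *dv+\int uv\,dV .
$$

A *solution* is a function $u\in H^1(M)$ with $\mathcal E_V(u,\cdot)=0$ on $H^1_0(M)$. Let $\Gamma\subset\partial M$ be open and nonempty. The Neumann datum of $u$ is the functional $\mathcal Nu:h\mapsto\mathcal E_V(u,\tilde h)$ on $C_c^\infty(\Gamma)$, where $\tilde h\in H^1(M)$ has trace $h$ on $\partial M$. For smooth data it equals $\partial_\nu u\,ds$. Put

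$$
\mathcal C(M,g,V;\Gamma)=\{(u|_\Gamma,\mathcal Nu):\ u\text{ a solution},\ \operatorname{supp}(u|_{\partial M})\subset\Gamma\}.
$$

No assumption is made on the Dirichlet spectrum.

**Theorem 1.** *For $j=1,2$, let $V_j$ be admissible on a surface $(M_j,g_j)$. Identify nonempty open subsets of $\partial M_1$ and $\partial M_2$ by a diffeomorphism, call them $\Gamma$, and put $\mathcal C_j=\mathcal C(M_j,g_j,V_j;\Gamma)$. Suppose that $\mathcal C_1\cap\mathcal C_2$ has finite codimension in both $\mathcal C_1$ and $\mathcal C_2$. Then there is a homeomorphism $F:M_1\to M_2$, conformal in the interior, such that*

$$
F|_\Gamma=\mathrm{id},\qquad F_*V_1=V_2 .
$$

*If the metrics are smooth, $F$ is a diffeomorphism. If $(M_1,g_1)=(M_2,g_2)$ and the identification is the identity, then $F=\mathrm{id}$ and $V_1=V_2$.*

**Corollary 2.** *On any surface, the Cauchy data on any nonempty open $\Gamma\subset\partial M$ determine a complex potential $q\in L\log L(M)$. In particular they determine $q\in L^p(M)$ for every $p>1$.*

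*Proof.* We check (1). Trudinger's inequality gives $\int e^{c|u|^2}\le C$ when $\|u\|_{H^1}\le1$. Put $q_n=|q|\mathbf 1_{|q|>n}$. The inequality $st\le s\log(1+s)+e^t$ gives, for such $u$ and any $\Lambda>0$,

$$
c\Lambda\int q_n|u|^2\le\int\Lambda q_n\log(1+\Lambda q_n)+C .
$$

Taking first $\Lambda$ and then $n$ large yields $\int q_n|u|^2\le\varepsilon\|u\|_{H^1}^2$. Since $|q|\le q_n+n$, (1) follows. ∎

By the trace theorem, Theorem 1 also covers bounded densities on smooth interior curves.

For a general $q\in L^1$, by an *$H^1$ solution* we mean $u\in H^1(M)$ with $qu\in L^1_{\rm loc}$ and $-\Delta_gu+qu=0$ in distributions.

**Theorem 3.** *Let $(M,g)$ be a surface with smooth metric. Let $\Psi:[0,\infty)\to[0,\infty)$ be nondecreasing, with $\Psi(0)=0$ and*

$$
\liminf_{t\to\infty}\frac{\Psi(t)}{t\log t}=0 .
$$

*There are real potentials $q_1\ne q_2$ in $L^1(M)$, vanishing near $\partial M$ and satisfying $\int\Psi(|q_j|)<\infty$, which have the same $H^1$ solutions. Hence they have the same Cauchy data on all of $\partial M$.*

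If the lower limit is positive, then $\int\Psi(|q|)<\infty$ implies $q\in L\log L$. So $L\log L$ is the exact Orlicz threshold, and the uniqueness theorem of [Ma] holds in $L^p$ if and only if $p>1$.

Theorem 1 goes beyond the results of §1.1 in four ways:

1. It reaches the endpoint $L\log L$ and singular measures. This is new even for a disc with full data.
2. It needs no derivative of the potential for partial data.
3. It recovers a surface of unknown topology and a potential from partial data. This is new even for smooth coefficients.
4. It allows a finite-dimensional defect. In particular, two local Dirichlet-to-Neumann maps that differ by a finite-rank operator are equal.

### 1.3. Method and credits

We use solutions with holomorphic phases $\xi\cdot\Phi$, where $\xi\in\mathbb R^k$ and $k$ is large. As a function of $\xi$, Alessandrini's integral agrees outside a ball with the Fourier transform of a finite measure on $\mathbb R^k$. The leading part of this measure is $V_1-V_2$, placed on a two-dimensional set. The higher Born terms give that set no mass. So we separate the leading term by mutual singularity of measures, and no rate of decay is needed.

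The integral equation for the solutions is Bukhgeim's [Bu], used on surfaces in [GT2, Ma]. Phases that are real on the inaccessible boundary come from [IUY1, GT1], and doubling appears in [Tz]. Cârstea and Wang [CW] average each Born term over the centre of a quadratic phase, which is related to our use of $\xi$.

Proposition 11 adapts the proof of Wiener's lemma, in the spirit of Beceanu and Goldberg [BG]. Lemma 10 adapts the classical theory of measures on independent sets [Ru, Ch. 5]. The determinant in §6 follows Luecking [Lu]. The recovery of the surface follows the strategy of [CLT], together with Belishev's use of function algebras [Be]. Hiding a region behind a singular potential, as in Theorem 3, appears in [GLU].

## 2. Passing to a closed surface

Let $\kappa<\infty$ bound the two codimensions in Theorem 1. Fix $\rho\in C_c^\infty(\Gamma)$ with $0\le\rho<1$ and $\rho\not\equiv0$. Fix also a smooth metric on $\Gamma\times[0,1)$. Attach the collar $\partial M_j\times[0,1)$ to $M_j$, and set

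$$
U=\{(x,t):0<t<\rho(x)\},\qquad M_j^e=M_j\cup\overline U .
$$

Then $M_j^e$ is a surface with smooth boundary $\{t=\rho(x)\}$. Let $S_j$ be its double, with reflection $\sigma$ and the reflected metric.

The measurable Riemann mapping theorem makes $S_j$ a closed Riemann surface on which $\sigma$ is antiholomorphic. Its charts are quasiconformal for the original smooth structure. Hence null sets, the space $H^1_{\rm loc}$ and the Dirichlet integral are the same in both structures [AIM].

We write $V_j$ also for the even measure $V_j+\sigma_*V_j$ on $S_j$. The restriction operator $H^1(S_j)\to L^2(|V_j|)$ is compact, so (1) holds on $S_j$. Let $\mathcal E_j$ be the corresponding form and $L_j$ the operator. A solution of $L_j$ on an open set is an $H^1_{\rm loc}$ function $u$ with $\mathcal E_j(u,\phi)=0$ for all compactly supported $\phi\in H^1$.

Fix $o\in U$, and let $U_0$ be its component in $U$. Choose the orientations so that the two complex structures agree on $U_0$. On the other components they agree up to conjugation, so harmonicity on $U$ has the same meaning in $S_1$ and $S_2$. Fix coordinate discs $D\Subset D'\Subset U_0$ centred at $o$, and put

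$$
Y_j=S_j\setminus\{o,\sigma o\},\qquad N_j=S_j\setminus(\overline D\cup\sigma\overline D).
$$

The support of $V_j$ is a compact subset of $N_j$ disjoint from $U\cup\sigma U$.

Call an odd solution $u_1$ of $L_1$ on $N_1$ *transferable* if some odd solution $u_2$ of $L_2$ on $N_2$ equals $u_1$ on $U\setminus\overline D$.

**Lemma 4.** *Given $\kappa+1$ odd solutions of $L_1$ on $N_1$, some linear combination with coefficients not all zero is transferable. The same holds with the indices exchanged.*

*Proof.* An odd solution $u_1$ has zero trace on $\partial M_1^e$. Extend $u_1|_{M_1^e}$ by zero to the rest of the collar. The extension is locally $H^1$ away from $\overline D$, so its trace on $\partial M_1$ is supported in $\operatorname{supp}\rho$. Thus $u_1|_{M_1}$ has Cauchy data in $\mathcal C_1$, depending linearly on $u_1$. It suffices to show that $u_1$ is transferable when these data lie in $\mathcal C_2$.

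Take a solution $u_2$ on $M_2$ with the same data. Extend it by $u_1$ on $U\setminus\overline D$ and by zero on the collar outside $U$. The traces on $\partial M_2$ match. So $u_2$ is locally $H^1$ away from $\overline D$ and has zero trace on $\partial M_2^e$.

Let $\phi_2$ be smooth in the original structure and compactly supported in $\operatorname{int}M_2^e\setminus\overline D$. Its restriction to $\partial M_2$ lies in $C_c^\infty(\{\rho>0\})$. So there is a Lipschitz function $\phi_1$, compactly supported in $\operatorname{int}M_1^e\setminus\overline D$, which equals $\phi_2$ on $U$. Equality of the Neumann data gives

$$
\mathcal E_2(u_2,\phi_2)=\mathcal E_1(u_1,\phi_1)=0.
$$

Now extend $u_2$ oddly. It pairs to zero with even test functions by symmetry. An odd test function on $N_2$ restricts on $M_2^e$ to an $H^1$ limit of functions $\phi_2$ as above. Hence $u_2$ is a solution on $N_2$. ∎

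Let $\mathcal R_j$ be the ring of meromorphic functions on $S_j$ with no pole in $Y_j$. Put $f^\sharp=\overline{f\circ\sigma}$ and

$$
\mathcal A_j=\{f\in\mathcal R_j:f^\sharp=f\},\qquad\text{so that}\quad \mathcal R_j=\mathcal A_j\oplus i\mathcal A_j .
$$

The fraction field of $\mathcal R_j$ is the field of all meromorphic functions on $S_j$. Indeed, the poles in $Y_j$ of any meromorphic function can be cancelled by a polynomial in a nonconstant element of $\mathcal R_j$.

Call $(z_1,\dots,z_n)\in Y_j^n$ *generic* if the $2n$ points $z_l,\sigma z_l$ are distinct.

**Lemma 5.** *For every $n$ there is a finite-dimensional real subspace $P\subset\mathcal A_j$, containing $1$, such that evaluation $P\to\mathbb C^n$ at every generic $n$-tuple is onto.*

*Proof.* Consider the elements of $\mathcal R_j$ with poles of order at most $n+\operatorname{genus}S_j$. By Riemann–Roch they take arbitrary values at any $2n$ distinct points of $Y_j$. Let $P$ consist of those that lie in $\mathcal A_j$. If $f(z_l)=c_l$ and $f(\sigma z_l)=\bar c_l$, then $(f+f^\sharp)/2\in P$ takes the value $c_l$ at $z_l$. ∎

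## 3. Exponential solutions

In this section we drop the index $j$. Let $\mu\ge|V|$ be a finite even measure with compact support in $N$ that satisfies (1).

We use two classical facts about a noncompact Riemann surface [Fo, §§26, 28]. It carries a holomorphic one-form without zeros, and it carries holomorphic one-forms with arbitrarily prescribed periods.

Fix a form without zeros on $Y$, and use only coordinates in which it equals $dz$. This defines global operators $\partial=\partial_z$ and $\bar\partial=\partial_{\bar z}$, a flat distance, and an area measure $\alpha$. The space $L^2(N)$ refers to $\alpha$, and a function $f$ is identified with the measure $f\alpha$. Then $L=-4\partial\bar\partial+V$.

Let $G$ be the Dirichlet Green function of $\partial\bar\partial$ on a smooth relatively compact domain of $Y$ containing $\overline N$. Let $A$ and $B$ be the operators on $N$ with kernels $\partial_zG(z,\zeta)$ and $\partial_{\bar z}G(z,\zeta)$. For every finite measure $f$ on $N$,

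$$
\bar\partial Af=f,\qquad\partial Bf=f .
$$

Both operators map $L^2(N)$ boundedly to $H^1(N)$. Their kernels are bounded by $CJ$, where $J(z,\zeta)=1/\operatorname{dist}(z,\zeta)$.

**Lemma 6.** *The kernel $J$ defines a bounded operator $L^2(N)\to L^2(\mu)$. The norm of the operator with kernel $J\mathbf 1_{\operatorname{dist}<\delta}$ tends to zero as $\delta\to0$.*

*Proof.* The rest of the kernel is bounded, so the second claim suffices. By a finite partition we may work in one chart.

Take $0\le\chi\in C_c^\infty(\mathbb C)$ equal to $1$ on the unit disc, and put $k_\delta(z)=\chi(z/\delta)/|z|$. This majorises the truncated kernel, and $|\widehat{k_\delta}(\eta)|\le C\delta/(1+\delta|\eta|)$. Hence

$$
\|k_\delta*f\|_2\le C\delta\|f\|_2,\qquad\|\nabla (k_\delta*f)\|_2\le C\|f\|_2 .
$$

For smooth $f\ge0$, (1) gives

$$
\int|k_\delta*f|^2d\mu\le C(\varepsilon+C_\varepsilon\delta^2)\|f\|_2^2 .
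$$

Approximation and Fatou's lemma extend this to all $f\ge0$ in $L^2$. Let $\delta\to0$ and then $\varepsilon\to0$. ∎

Consequently the operators

$$
A:L^2(N)\to L^2(\mu),\qquad B_V:L^2(\mu)\to L^2(N),\quad B_Vh=B(hV),
$$

are given by absolutely convergent integrals. They are norm limits of operators with bounded kernels, hence compact. By density, the first agrees with $A:L^2(N)\to H^1(N)$ followed by restriction.

For a smooth unimodular function $\theta$, define on $L^2(\mu)$

$$
T_\theta h=\tfrac14A\big(\bar\theta\,B_V(\theta h)\big).
$$

**Lemma 7.** *Let $E$ and $a$ be holomorphic on $Y$, with $E$ nowhere zero. Put $\theta=E/\bar E$ and let $f\in L^2(N)$. If $1-T_\theta$ is invertible, then*

$$
m=a+\tfrac14A\big(\bar\theta\,B(\theta mV-f)\big) \tag{2}
$$

*has a solution $m\in H^1(N)$, linear in $(a,f)$, and $L(Em)=\bar Ef$.*

*Moreover, if $\theta_\tau\to0$ weak-\* in $L^\infty(N)$, then $A\bar\theta_\tau B_V\to0$ in norm, both as an operator into $L^2(\mu)$ and as an operator into $L^2(N)$. In particular $\|T_{\theta_\tau}\|\to0$.*

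*Proof.* Solve (2) in $L^2(\mu)$. Its right side then defines the required $H^1$ function. We have $4\bar\partial(Em)=\bar E\,B(\theta mV-f)$, and therefore $4\partial\bar\partial(Em)=EmV-\bar Ef$.

For the last claim, multiplication by $\bar\theta_\tau$ is uniformly bounded and tends to zero in the weak operator topology. It is composed with compact operators on both sides, so the product tends to zero in norm. ∎

The weak-\* hypothesis holds if locally $\theta_\tau=e^{i\tau\psi}c_\tau$, where $\psi$ is real, harmonic and nonconstant and $c_\tau$ is bounded in $C^1$. To see this, integrate by parts away from the discrete critical set of $\psi$ and use density in $L^1$.

**Lemma 8.** *Let $\varphi$ be real, harmonic and nonconstant on $Y$. For all large $\tau$, and all compactly supported $w\in H^1(N)$ with $Lw\in L^2(N)$,*

$$
\|e^{-\tau\varphi}w\|_{L^2(N)}\le C\|e^{-\tau\varphi}Lw\|_{L^2(N)} .
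$$

*Proof.* The holomorphic form $\omega=d\varphi+i*d\varphi$ has imaginary periods. Take holomorphic forms $\omega_l$ with periods $2\pi i\delta_{ln}$ over a basis of the finitely generated free group $H_1(Y,\mathbb Z)$. Choose $t_l=t_l(\tau)\in[0,1)$ so that $-\tau\omega+\sum t_l\omega_l$ has periods in $2\pi i\mathbb Z$. Then

$$
E_\tau(z)=\exp\Big(-\tau\varphi(z_0)+\int_{z_0}^z\big(-\tau\omega+\textstyle\sum t_l\omega_l\big)\Big)
$$

is single valued. On $N$, $|E_\tau|$ is comparable to $e^{-\tau\varphi}$, uniformly in $\tau$. By the remark above, $E_\tau/\bar E_\tau\to0$ weak-\*.

For large $\tau$ and $f\in L^2(N)$, Lemma 7 with $a=0$ gives $m$ with $L(E_\tau m)=\bar E_\tau f$ and $\|m\|_{L^2(N)}\le C\|f\|_2$. Since $w$ has compact support,

$$
\Big|\int w\bar E_\tau f\,d\alpha\Big|=|\mathcal E(w,E_\tau m)|=\Big|\int (Lw)E_\tau m\,d\alpha\Big|\le C\|E_\tau Lw\|_2\|f\|_2 .
$$

Take the supremum over $\|f\|_2=1$. ∎

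## 4. Recovery of the surface

**Proposition 9.** *There is a biholomorphism $F:S_1\to S_2$ which commutes with $\sigma$, is the identity on $\overline U$, and maps $M_1$ onto $M_2$.*

*Proof.* We use §3 on $S_j$ with $\mu=|V_j|$. Let $\Phi\in\mathcal A_1$ be nonconstant and put $\varphi_1=\operatorname{Re}\Phi$.

**Step 1: a harmonic function on $Y_2$ with the same singularity.** Cut off $\varphi_1$ inside $D$ and add its mirror image. This gives an even function $\psi$ on $Y_2$ equal to $\varphi_1$ near $o$. The form $d*d\psi$ vanishes near the punctures. Its integral is zero, because $*d\varphi_1=d\operatorname{Im}\Phi$ has no period around $o$. So $d*d\psi=d*d\psi_0$ for a real smooth function $\psi_0$ on $S_2$, which we may take even.

The function $\varphi_2=\psi-\psi_0$ is even, harmonic and nonconstant on $Y_2$. The difference $h=\varphi_1-\varphi_2$ extends harmonically to all of $U$. Adding a constant to $\varphi_2$, we arrange that $h(o)=0$.

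**Step 2: $h=0$ on $U$.** Fix a normed $(\kappa+1)$-dimensional space of holomorphic functions on $Y_1$. For $a$ in this space and large $\tau$, Lemma 7 gives a solution $e^{\tau\Phi}m_\tau[a]$ of $L_1$. It is linear in $a$, and $m_\tau[a]\to a$ in $L^2(N_1)$ uniformly on the unit sphere.

By Lemma 4 there is a unit vector $a_\tau$ such that, with $u_\tau=e^{\tau\Phi}m_\tau[a_\tau]$, the odd solution $w_\tau=u_\tau-u_\tau\circ\sigma$ is transferable. Let $w'_\tau$ be its partner on $N_2$. Pass to a sequence $\tau\to\infty$ along which $a_\tau\to a\ne0$. In $L^2(N_1)$,

$$
e^{-\tau\varphi_1}w_\tau=e^{i\tau\operatorname{Im}\Phi}a-e^{-i\tau\operatorname{Im}\Phi}\,a\circ\sigma+o(1).
$$

Since $e^{2i\tau\operatorname{Im}\Phi}\to0$ weak-\*, every nonempty open $O\subset N_1$ satisfies

$$
\|e^{-\tau\varphi_1}w_\tau\|_{L^2(O)}^2\longrightarrow\int_O(|a|^2+|a\circ\sigma|^2)\,d\alpha\in(0,\infty). \tag{3}
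$$

Take an even $\chi\in C_c^\infty(N_2)$ equal to $1$ outside a compact subset of $D'\cup\sigma D'$. Then $L_2(\chi w'_\tau)=[-\Delta,\chi]w'_\tau$ is supported in a compact subset of $D'\setminus\overline D$ and its mirror image. On $D'\setminus\overline D$ the function $w_\tau'=w_\tau$ is harmonic. Interior gradient estimates on discs of radius $1/\tau$, together with (3) and oddness, give

$$
\|e^{-\tau\varphi_2}L_2(\chi w'_\tau)\|_2\le C\tau\exp\big(\tau\max_{\overline{D'}}h\big).
$$

For any disc $O\Subset U\setminus\overline{D'}$, (3) also gives

$$
\|e^{-\tau\varphi_2}\chi w'_\tau\|_2\ge c_O\exp\big(\tau\inf_Oh\big)
$$

for large $\tau$, with $c_O>0$. Apply Lemma 8, let $\tau\to\infty$, and shrink $O$ to a point. We obtain $h\le\max_{\overline{D'}}h$ on $U$.

By the strong maximum principle, $h=0$ on $U_0$. Hence $h\le0$ on $U$. The same argument for $-\Phi$ gives $h\ge0$.

**Step 3: the function fields agree.** The form $\omega_\Phi=d\varphi_2+i*d\varphi_2$ is holomorphic on $Y_2$ and equals $d\Phi$ on $U_0\setminus\{o\}$. It satisfies $\sigma^*\omega_\Phi=\overline{\omega_\Phi}$, so it is meromorphic on $S_2$. Apply the construction to $\Phi^2$ as well, and set

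$$
\Phi'=\frac{\omega_{\Phi^2}}{2\,\omega_\Phi}.
$$

This is a meromorphic function on $S_2$ with $(\Phi')^\sharp=\Phi'$ and $\Phi'=\Phi$ on $U_0$. By the identity theorem, $d\Phi'=\omega_\Phi$. So $\Phi'$ has no pole in $Y_2$ and $\operatorname{Re}\Phi'=\varphi_2$. Thus $\Phi'\in\mathcal A_2$, and

$$
\operatorname{Re}\Phi'=\operatorname{Re}\Phi\quad\text{on }U\setminus\{o\}. \tag{4}
$$

Exchanging the indices, we see that analytic continuation from $U_0$ is an algebra isomorphism $\mathcal A_1\to\mathcal A_2$. It extends to a $\mathbb C$-isomorphism $f\mapsto f'$ of the fields of meromorphic functions. This isomorphism commutes with $\sharp$, and $f'=f$ on $U_0$.

**Step 4: the map.** An isomorphism over $\mathbb C$ between the function fields of closed Riemann surfaces is induced by a biholomorphism. So there is $F:S_1\to S_2$ with $f'\circ F=f$ for all $f$. Meromorphic functions separate points. Hence $F=\mathrm{id}$ on $U_0$ and $F\sigma=\sigma F$.

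The complement of the fixed set of $\sigma$ has two components, and $\operatorname{int}M_j^e$ is the one containing $U_0$. So $F(\operatorname{int}M_1^e)=\operatorname{int}M_2^e$. For $z\in U\setminus\{o\}$, (4) shows that every element of $\mathcal A_2$ has the same real part at $z$ and at $F(z)$. If these points were different they would form a generic pair, contradicting Lemma 5. So $F$ is the identity on $\overline U$.

Finally, $\operatorname{int}M_j=\operatorname{int}M_j^e\setminus\overline U$, so $F(M_1)=M_2$. ∎

## 5. The solutions as Fourier transforms

Identify $S_1$ with $S_2$ by $F$, and write $S,Y,N$. Lemma 4 remains valid, because $F$ is the identity on $U$ and commutes with $\sigma$. Put

$$
\mu=|V_1|+|V_2|,\qquad r=\kappa+1 .
$$

Take $P$ from Lemma 5 with $n=4r+2$, and a basis $1,\Phi_1,\dots,\Phi_k$ of $P$. From now on

$$
\Phi=(\Phi_1,\dots,\Phi_k),\qquad X=2\operatorname{Im}\Phi:Y\to\mathbb R^k .
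$$

We have $X\circ\sigma=-X$. Lemma 5 implies:

$$
X(z_1),\dots,X(z_n)\text{ are linearly independent for every generic tuple with }n\le4r+2. \tag{5}
$$

The measure $\mu_0=\mu+\alpha|_N+\sigma_*(\alpha|_N)$ is finite and even. It has no atoms and gives no mass to the fixed set of $\sigma$. So $\mu_0^{\otimes n}$-almost every tuple is generic. Define

$$
\lambda=X_*\mu_0,\qquad\Sigma_n(z_1,\dots,z_n)=\sum_{l=1}^nX(z_l),\qquad K=\Sigma_r(\overline N^{\,r}).
$$

The measure $\lambda$ is invariant under $y\mapsto-y$, and $K$ is compact.

**Lemma 10.**

*(a) $K$ has Lebesgue measure zero, and $\lambda^{*n}(K)=0$ for every $n>r$.*

*(b) If a finite complex measure $\nu\ll\mu_0^{\otimes r}$ is invariant under permutations of the variables and $(\Sigma_r)_*\nu=0$, then $\nu=0$.*

*(c) The image of $(\alpha|_N)^{\otimes k}$ under $\Sigma_k$ is absolutely continuous with respect to Lebesgue measure.*

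*Proof.* (a) We claim that $\lambda^{*(r+1)}(K+y)=0$ for every $y\in\mathbb R^k$. Otherwise $\Sigma_{r+1}^{-1}(K+y)$ has positive $\mu_0^{\otimes(r+1)}$-measure. Its Cartesian square then contains a generic $(2r+2)$-tuple $(z,z')$, and

$$
\sum_{l=1}^{r+1}X(z_l)-\sum_{l=1}^{r+1}X(z'_l)\in K-K .
$$

An element of $K-K$ is a linear combination of $2r$ values of $X$. We obtain a linear relation involving at most $4r+2$ orbits of $\sigma$, where fixed points contribute zero. Some orbit of the tuple $(z,z')$ contains none of the other $2r$ points, so its coefficient is $\pm1$. This contradicts (5).

The claim gives $\lambda^{*n}(K)=0$ for $n>r$ by Fubini's theorem. Integrating the claim in $y$ shows that $K$ is Lebesgue null.

(b) By (5), two generic $r$-tuples with the same image under $\Sigma_r$ differ by a permutation. Let $Z$ be a compact, permutation invariant set of generic tuples. Then $\Sigma_r^{-1}(\Sigma_rZ)$ differs from $Z$ only by nongeneric tuples, so $\nu(Z)=0$. By regularity, $\nu$ vanishes on all invariant Borel sets. It therefore annihilates all bounded invariant Borel functions. Since $\nu$ is itself invariant, $\nu=0$.

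(c) For $\xi\ne0$, the function $\xi\cdot X$ is nonconstant on $N$. So the ranges of the differentials $dX(\zeta)$, $\zeta\in N$, span $\mathbb R^k$, and $\Sigma_k$ has rank $k$ somewhere on $N^k$. It is real analytic and $N^k$ is connected. Hence it is a submersion almost everywhere, which proves (c). ∎

Let $\beta$ be a finite positive measure on $\mathbb R^k$. We say that a family $(h_\xi)_{\xi\in\mathbb R^k}$ in $L^2(\mu)$ has *type $\beta$* if

$$
h_\xi(z)=\int_\Omega e^{i\xi\cdot y(s)}\,Q(z,s)\,ds,\qquad \int_\Omega|Q(\cdot,s)|\,ds\in L^2(\mu),\qquad y_*(ds)\ll\beta,
$$

for some $\sigma$-finite measure space $(\Omega,ds)$ and measurable functions $y$ and $Q$. We use the convention $\hat\nu(\xi)=\int e^{i\xi\cdot y}d\nu(y)$. The Cauchy–Schwarz inequality and Fubini's theorem give the following rule.

**Product rule.** *Let $h$ and $h'$ have types $\beta$ and $\beta'$, and let $|W|\le\mu$. Then*

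$$
\int h_\xi h'_\xi\,dW\qquad\text{and}\qquad\int e^{i\xi\cdot X}h_\xi h'_\xi\,dW
$$

*are Fourier transforms of finite measures. These measures are absolutely continuous with respect to $\beta*\beta'$ and $\lambda*\beta*\beta'$, respectively.*

Let $V$ be $V_1$ or $V_2$. For $E=e^{\xi\cdot\Phi}$ we have $E/\bar E=e^{i\xi\cdot X}$, and the operator of §3 becomes

$$
T_\xi h(z)=\frac14\iint A(z,\zeta)B(\zeta,w)\,e^{i\xi\cdot(X(w)-X(\zeta))}h(w)\,dV(w)\,d\alpha(\zeta). \tag{6}
$$

By Lemma 6, all iterates of (6) converge absolutely. So $T_\xi^na$ has type $\lambda^{*2n}$ for each $a\in L^2(\mu)$, where $\lambda^{*0}=\delta_0$.

Let $\gamma$ be the standard Gaussian measure on $\mathbb R^k$. It has the same null sets as Lebesgue measure.

**Proposition 11.** *There is $R$ such that $1-T_\xi$ is invertible for $|\xi|\ge R$. For each $a\in L^2(\mu)$ there is a family $h_\xi$ of type $\gamma$ such that*

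$$
(1-T_\xi)^{-1}a=\sum_{n=0}^{k-1}T_\xi^na+h_\xi,\qquad|\xi|\ge R .
$$

*Proof.* Let $\mathcal X=L^2(\mu;L^1(\mathbb R^k))$. For $f\in\mathcal X$, the family $\hat f_\xi(z)=\int e^{i\xi\cdot y}f(z,y)\,dy$ has type $\gamma$, and $\|\hat f_\xi\|_{L^2(\mu)}\le\|f\|_{\mathcal X}$. By Lemma 6, the operator

$$
\mathbf Tf(z,y)=\frac14\iint A(z,\zeta)B(\zeta,w)\,f\big(w,y-X(w)+X(\zeta)\big)\,dV(w)\,d\alpha(\zeta)
$$

is bounded on $\mathcal X$. It satisfies $\widehat{\mathbf Tf}_\xi=T_\xi\hat f_\xi$.

*The kernel of $T^k_\xi$.* Let $H(z,w)$ be the kernel of the bounded operator $(JJ^*)^k$ on $L^2(\mu)$. Consider the finite measure

$$
4^{-k}\,d\mu(w_0)\prod_{l=1}^kA(w_{l-1},\zeta_l)B(\zeta_l,w_l)\,d\alpha(\zeta_l)\,dV(w_l),
$$

and push it forward by the map

$$
(z,w,y)=\Big(w_0,\ w_k,\ \sum_{l=1}^k\big(X(w_l)-X(\zeta_l)\big)\Big).
$$

Apply Lemma 10(c) in the variables $\zeta_l$, with the $w_l$ fixed. It shows that the image has a density $\mathcal K(z,w,y)$ with respect to $\mu\otimes\mu\otimes dy$. By construction, $T_\xi^k$ has kernel $\int e^{i\xi\cdot y}\mathcal K\,dy$, and $\int|\mathcal K|\,dy\le CH$ almost everywhere.

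*Removing low frequencies.* Take a Schwartz function $\eta$ with $\hat\eta(0)=1$ and $\hat\eta(\xi)=0$ for $|\xi|\ge1$. Put

$$
\eta_R(y)=R^k\eta(Ry),\qquad\mathcal K_R=\mathcal K-\eta_R*_y\mathcal K,\qquad H_R=\int|\mathcal K_R|\,dy .
$$

Then $H_R\le C'H$. Since $\eta_R$ is an approximate identity in $L^1$, we have $H_R\to0$ almost everywhere as $R\to\infty$.

We claim that $H_R\to0$ in operator norm on $L^2(\mu)$. Split each factor $J$ as in Lemma 6. This gives $H=H'+H''$, where both kernels are nonnegative, $H'$ is bounded, and $H''$ has arbitrarily small operator norm. Now

$$
H_R\le\min(H_R,C'H')+C'H''.
$$

The first term tends to zero in $L^2(\mu\otimes\mu)$ by dominated convergence, hence in operator norm. This proves the claim.

*Summation.* Fix $R$ so that $H_R$ has norm at most $1/2$. Then

$$
\mathbf Kf(z,\cdot)=\int\mathcal K_R(z,w,\cdot)*f(w,\cdot)\,d\mu(w)
$$

has norm at most $1/2$ on $\mathcal X$. For $|\xi|\ge R$, the kernel of $T_\xi^k$ equals $\int e^{i\xi\cdot y}\mathcal K_R\,dy$. For such $\xi$ it follows that $\widehat{\mathbf Kf}_\xi=T_\xi^k\hat f_\xi$ and $\|T_\xi^k\|\le1/2$. In particular the Neumann series for $(1-T_\xi)^{-1}$ converges.

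The function $f(z,y)=\int\mathcal K(z,w,y)a(w)\,d\mu(w)$ lies in $\mathcal X$, and $\hat f_\xi=T_\xi^ka$. Hence

$$
\sum_{n=0}^{k-1}\sum_{l=0}^\infty\mathbf T^n\mathbf K^lf
$$

converges in $\mathcal X$, and its Fourier transform equals $\sum_{n\ge k}T_\xi^na$ for $|\xi|\ge R$. Take this transform as $h_\xi$. ∎

## 6. Recovery of the potential

Put $W=V_1-V_2$. This is an even measure without atoms. We show that $W=0$.

**Step 1: the integral identity.** Let $u$ be a transferable odd solution of $L_1$, with partner $u'$. Let $v$ be any solution of $L_2$ on $N$. The difference $u-u'$ vanishes on $(U\cup\sigma U)\cap N$, so it has compact support in $N$. It satisfies $L_2(u-u')=-uW$. Test this equation with $\chi v$, where $\chi\in C_c^\infty(N)$ equals $1$ near the supports of $u-u'$ and $\mu$. We obtain

$$
\int uv\,dW=-\mathcal E_2(u-u',v)=0 . \tag{7}
$$

**Step 2: a vanishing determinant.** Choose linearly independent holomorphic functions $b_1,\dots,b_r$ on $Y$. The space of holomorphic functions on $Y$ is infinite dimensional. So we can then choose linearly independent holomorphic functions $a_1,\dots,a_r$ with

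$$
\int a_ib_j\,dW=0\qquad(1\le i,j\le r). \tag{8}
$$

Let $T_{1,\xi}$ and $T_{2,\xi}$ be the operators (6) for $V_1$ and $V_2$. Take $R$ large enough for both. For $|\xi|\ge R$, Lemma 7 gives solutions $u_i$ of $L_1$ and $v_j$ of $L_2$:

$$
u_i=e^{\xi\cdot\Phi}m_i,\quad m_i=(1-T_{1,\xi})^{-1}a_i,\qquad v_j=e^{-\xi\cdot\Phi}n_j,\quad n_j=(1-T_{2,-\xi})^{-1}b_j .
$$

Define

$$
s_{ij}(\xi)=\int(u_i\circ\sigma-u_i)\,v_j\,dW .
$$

Since $r=\kappa+1$, Lemma 4 and (7) show that the rows of this matrix are linearly dependent. Thus

$$
\det[s_{ij}(\xi)]=0\qquad(|\xi|\ge R). \tag{9}
$$

**Step 3: the entries as Fourier transforms.** Since $W$ is even and $\Phi\circ\sigma=\bar\Phi$,

$$
s_{ij}(\xi)=\int e^{i\xi\cdot X}\,m_i\,(n_j\circ\sigma)\,dW-\int m_in_j\,dW .
$$

Insert the expansions of Proposition 11 and apply the product rule. Composition with $\sigma$ preserves types because $\mu$ is even. Replacing $\xi$ by $-\xi$ preserves the types that occur, because $\lambda$ and $\gamma$ are symmetric. The terms are as follows.

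- A product of Born terms of orders $n$ and $l$ gives a measure $\ll\lambda^{*(2n+2l+1)}$ in the first integral, and $\ll\lambda^{*(2n+2l)}$ in the second.
- The term $n=l=0$ in the second integral vanishes by (8).
- Every term containing a family of type $\gamma$ gives a measure that is absolutely continuous with respect to Lebesgue measure.

Therefore $s_{ij}=\hat\nu_{ij}$ for $|\xi|\ge R$, where

$$
\nu_{ij}=\nu_{ij}^0+\nu'_{ij},\qquad\nu^0_{ij}=X_*\big(a_i\,(b_j\circ\sigma)\,W\big)\ll\lambda .
$$

Here $\nu'_{ij}$ is a finite sum of finite measures. Each of them is absolutely continuous with respect to Lebesgue measure or to some $\lambda^{*n}$ with $n\ge2$.

**Step 4: isolating the leading term.** In the commutative convolution algebra of finite measures on $\mathbb R^k$, put

$$
\nu=\det[\nu_{ij}],\qquad\nu^0=\det[\nu^0_{ij}].
$$

By (9), $\hat\nu$ has compact support. So $\nu$ is absolutely continuous with respect to Lebesgue measure.

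Each term in the expansion of $\nu-\nu^0$ has $r$ factors, at least one of which comes from some $\nu'_{ij}$. It is therefore absolutely continuous with respect to Lebesgue measure or to some $\lambda^{*n}$ with $n\ge r+1$. By Lemma 10(a),

$$
|\nu|(K)=|\nu-\nu^0|(K)=0 .
$$

But $\nu^0$ is concentrated on $K$. Hence $\nu^0=0$.

Expanding the determinant and symmetrising gives

$$
\nu^0=\frac1{r!}(\Sigma_r)_*\Big(\det[a_i(z_l)]\,\det[b_j(\sigma z_l)]\;W^{\otimes r}\Big).
$$

The measure in parentheses is invariant under permutations. By Lemma 10(b),

$$
\det[a_i(z_l)]\,\det[b_j(\sigma z_l)]=0\qquad|W|^{\otimes r}\text{-almost everywhere}. \tag{10}
$$

On the other hand, the zero set of $\det[a_i(z_l)]$ is $|W|^{\otimes r}$-null. This follows by induction on the size of the matrix and Fubini's theorem. Indeed, when the minor with $i,l<r$ is nonzero, the determinant is a nontrivial linear combination of the functions $a_i(z_r)$. It has countably many zeros in $z_r$, and $|W|$ has no atoms. The same argument applies to the second determinant.

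So (10) forces $|W|^{\otimes r}=0$, that is, $W=0$.

**End of the proof of Theorem 1.** Restricting to $M_1$, we have a homeomorphism $F:M_1\to M_2$, conformal in the interior, with $F_*V_1=V_2$ and $F=\mathrm{id}$ on $\{\rho>0\}$.

Given $x\in\Gamma$, repeat the construction with some $\rho'\ge\rho$ such that $\rho'(x)>0$. The new map and $F$ are holomorphic on the connected surface $\operatorname{int}M_1^e$, and both are the identity on $U_0$. They therefore coincide there, and by continuity $F(x)=x$.

If the metrics are smooth, Schwarz reflection in boundary isothermal charts shows that $F$ and $F^{-1}$ are smooth up to the boundary. If the surfaces coincide and the identification is the identity, then $S_1=S_2$ from the start, and $F=\mathrm{id}$ by the identity theorem. ∎

## 7. Proof of Theorem 3

Work in a relatively compact interior isothermal chart $\{|x|<3\}$. Passing to the Euclidean Laplacian multiplies potentials by a function bounded above and below by positive constants. The hypothesis on $\Psi$ is unchanged when $\Psi(t)$ is replaced by $\Psi(Ct)$. So we may assume that the metric is Euclidean in the chart.

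**A small resonant well.** Let $B$ be a disc with centre $x_0$ and radius $R$. With $J_0,J_1$ the Bessel functions, consider

$$
s\longmapsto\frac{sJ_1(s)}{J_0(s)}\,\log\frac{R\sqrt t}{s},\qquad0<s\le1 .
$$

This function tends to $0$ as $s\to0$, and for large $t$ it exceeds $1$ at $s=1$. Choose $s$ where it equals $1$, and put $\delta=s/\sqrt t$. We have $sJ_1(s)/J_0(s)\ge cs^2$, and the logarithm is at least $\frac14\log t$ when $t\ge R^{-4}$. Hence

$$
\delta^2\le\frac{C}{t\log t},
$$

with an absolute constant $C$. Put $q_B=-t\mathbf 1_{|x-x_0|<\delta}$. Then

$$
\int\big(|q_B|+\Psi(|q_B|)\big)\le C\,\frac{t+\Psi(t)}{t\log t}. \tag{11}
$$

By hypothesis, a suitable large $t$ makes the right side as small as we wish.

The function

$$
w(x)=\begin{cases}J_0(\sqrt t\,|x-x_0|)/J_0(s),&|x-x_0|\le\delta,\\[2pt] \log(R/|x-x_0|)/\log(R/\delta),&\delta\le|x-x_0|\le R\end{cases}
$$

is $C^1$ by the choice of $s$. It solves $-\Delta w+q_Bw=0$. On $\partial B$ it vanishes and has a nonzero constant normal derivative. Any $H^1$ solution $u$ of the same equation near $\overline B$ is locally $H^2$, so Green's formula gives

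$$
\int_{\partial B}u\,ds=0 . \tag{12}
$$

**A wall of wells.** For each $n\ge3$, divide the unit circle into $2^n$ equal arcs $I_{n,l}$, with midpoints $c_{n,l}$. Let $B_{n,l}$ be the disc with centre $(1+\frac32 2^{-n})c_{n,l}$ and radius $2^{-n}/10$. These discs have disjoint closures, lie outside the closed unit disc, and accumulate only on the unit circle. Choose the wells so that the quantities (11) are summable. Set

$$
q_1=\sum_{n,l}q_{B_{n,l}},\qquad q_2=q_1+\mathbf 1_{|x|<1}.
$$

Both potentials have the required integrability.

Let $u$ be an $H^1$ solution for either potential. It satisfies (12) on every $\partial B_{n,l}$. The box

$$
Q_{n,l}=\{x:\ 1<|x|<1+2^{1-n},\ x/|x|\in I_{n,l}\}
$$

contains $B_{n,l}$. After rescaling by $2^n$, these boxes are uniformly bi-Lipschitz to a square. The Poincaré and trace inequalities, together with (12), give

$$
\int_{I_{n,l}}|u|^2\,ds\le C2^{-n}\int_{Q_{n,l}}|\nabla u|^2\,dx .
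$$

Sum over $l$ and let $n\to\infty$. The trace of $u$ on the unit circle is zero.

In the unit disc, $u$ solves $-\Delta u=0$ or $-\Delta u+u=0$, so $u=0$ there. Thus $q_1u=q_2u$, and $u$ solves both equations. The two potentials have the same $H^1$ solutions. ∎
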